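# Entropy and measure equivalence of mapping tori

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the groups $\langle a,b,t\mid tat^{-1}=a^m,\ tbt^{-1}=b^n\rangle$ up to measure equivalence, the complete invariant being the ratio between $\log|m|$ and $\log|n|$. More generally, mapping tori of free products of ergodic integer matrices are classified by their entropies up to a common factor, and this factor is the index of every coupling. No integrability is assumed.

## 1. Introduction

Measure equivalence, introduced by Gromov [Gro93], forgets the geometry of amenable groups. By the theorems of Dye [Dye59] and Ornstein–Weiss [OW80], the countably infinite ones form a single class, and consequently a free product of two of them is always measure equivalent to $\mathbb F_2$. Much less is known about amalgams and HNN extensions of amenable groups over an infinite subgroup, for which the cost is one and all $\ell^2$-Betti numbers vanish [Gab00, Gab02]. The Baumslag–Solitar groups, studied by Kida [Kid14], were recently shown by Gaboriau, Poulin, Tserunyan, Tucker-Drob and Wróbel [GPTTW26] to form only three classes. Rigidity is known for certain amalgams of groups which are themselves rigid [Kid11], and for polygons of Baumslag–Solitar groups [HH22].

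The present paper concerns the amalgams of two solvable Baumslag–Solitar groups over the stable letter,
$$W(m,n):=\langle a,b,t\mid tat^{-1}=a^m,\ tbt^{-1}=b^n\rangle,\qquad m,n\in\mathbb Z\setminus\{0\}.$$
These ascending HNN extensions of $\mathbb F_2$ are known from the work of Wehrfritz [Weh73] and Druţu–Sapir [DS05] on non-linear residually finite groups. To our knowledge their measure equivalence classification has been open, and it was not known whether any two of them with $|m|,|n|\geq2$ can be distinguished. We obtain a complete answer.

**Theorem A** (see Theorem 4.5). *The groups $W(m,n)$ and $W(m',n')$ are measure equivalent if and only if the vectors $(\log|m|,\log|n|)$ and $(\log|m'|,\log|n'|)$ agree up to order and multiplication by a positive real number.*

The logarithms are entropies. Call a matrix $M\in \mathrm M_d(\mathbb Z)$ with non-zero determinant *ergodic* if none of its eigenvalues is a root of unity, and put $h(M):=\sum_{|\lambda|>1}\log|\lambda|$, summing over eigenvalues with multiplicity. Denote by $G(M_1,\dots,M_k)$ the mapping torus of the endomorphism $M_1*\dots*M_k$ of $\mathbb Z^{d_1}*\dots*\mathbb Z^{d_k}$.

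**Theorem B** (see Theorem 4.4). *For ergodic matrices $M_1,\dots,M_k$ and $M'_1,\dots,M'_l$ with $k,l\geq2$ the following are equivalent.*

1. *$G(M_1,\dots,M_k)$ and $G(M'_1,\dots,M'_l)$ are measure equivalent.*
2. *$k=l$ and there is a $\kappa>0$ such that, after reordering, $h(M_i)=\kappa h(M_i')$ for all $i$.*

*In this case every coupling of the two groups has index $\kappa$.*

It follows that the one-relator groups $\langle a,t\mid t^kat^{-k}=a^m\rangle$ with $k,|m|\geq2$ are classified by $k$ up to measure equivalence, and by $(k,|m|)$ up to orbit equivalence (Corollary 4.6). The main ingredient in both theorems is the following relative version of the Ornstein–Weiss theorem, in which $A_M$ is the mapping torus of $M$ and $t$ its stable letter.

**Theorem C** (see Theorem 3.7). *Let $M$ and $M'$ be ergodic. Then $h(M)=h(M')$ if and only if $A_M$ and $A_{M'}$ admit free, ergodic, probability measure preserving actions on one space such that the two groups have the same orbits and the two stable letters have the same orbits.*

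The couplings are built by a random and approximate variant of the Følner tilings of [DKLMT22], arranged so as to respect the stable letter. The passage from a coupling to an isomorphism of Bass–Serre trees follows the strategy of [Kid11] and uses ideas of Adams [Ada94] and Bowen [Bow18]. The ratios in Theorem B may be compared with the stretch factors of [CM17], which are quasi-isometry invariants of splittings over two-ended groups.

## 2. Preliminaries

### 2.1. Couplings

Groups are countable, measure spaces are standard and $\sigma$-finite, and null sets are ignored. A *coupling* of $G$ and $G'$ is a non-zero measure space $(\Omega,\eta)$ with commuting, free, measure preserving actions of $G$ and $G'$, each having a fundamental domain of finite measure. Its *index* is $\eta(\Omega/G)/\eta(\Omega/G')$, and the groups are *measure equivalent* (ME) if a coupling exists.

Couplings can be composed, whereby indices multiply, and they can be decomposed into ergodic ones. Ergodic couplings correspond to stable orbit equivalences between free, ergodic, probability measure preserving (pmp) actions, with the index as compression constant. In particular, two groups admit orbit equivalent such actions if and only if they have an ergodic coupling of index one; see [Fur99].

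### 2.2. Integer matrices

For $M\in\mathrm M_d(\mathbb Z)$ with $\det M\neq0$, put $N:=\bigcup_{j\geq0}M^{-j}\mathbb Z^d$. Then $A_M=N\rtimes\langle t\rangle$, where $tut^{-1}=Mu$.

For the rest of this subsection $M$ is ergodic and $h:=h(M)$. Write $\mathbb R^d=E^+\oplus E^-$, where the two invariant subspaces correspond to the eigenvalues of modulus $>1$ and $\leq1$, respectively. Let $\pi$ be the projection onto $E^+$, and fix parallelepipeds $B^\pm$ centred at $0$ and spanning $E^\pm$. As $j\to\infty$, the norm of $M^{-j}|_{E^+}$ decays exponentially and that of $M^j|_{E^-}$ is $O(j^d)$. Moreover, $|\det M|_{E^+}|=e^h$.

By Kronecker's theorem, the eigenvalues of $M$ on the span of $E^-\cap\mathbb Z^d$ are roots of unity. Hence $E^-\cap\mathbb Z^d=\{0\}$ and $h>0$. By [Kat71, Lemma 3] there is therefore a $c>0$ such that
$$\|\pi(w)\|\geq c\|w\|^{-d}\quad\text{for all } w\in\mathbb Z^d\setminus\{0\}.\tag{2.1}$$

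We also use the following elementary count. If $D$ is a symmetric convex body with $[-1,1]^d\subset\varepsilon D$, where $\varepsilon\leq1$, then
$$(1-\varepsilon)^d\operatorname{vol}D\leq|\mathbb Z^d\cap(x+D)|\leq(1+\varepsilon)^d\operatorname{vol}D\quad\text{for all }x\in\mathbb R^d.\tag{2.2}$$

**Lemma 2.1.** *For every finite $S\subset N\setminus\{0\}$ there is an $R$ such that $b_0+M^{p_1}b_1+M^{p_2}b_2+M^{p_3}b_3\neq0$ whenever all $b_i\in S$ and all $|p_i|\geq R$.*

*Proof.* Otherwise there is a sequence of vanishing sums with all $|p_i|\to\infty$. After passing to a subsequence, the $b_i$ are fixed and each $p_i-p_j$ is either constant or tends to $\pm\infty$. Merging terms at constant distance gives relations $b_0+\sum_iM^{p_i}\tilde b_i=0$ in which all gaps between the exponents tend to infinity. As $b_0\neq0$, the automorphism of $\widehat N$ dual to $M$ is then not mixing of all orders. But it is ergodic, and ergodic automorphisms of compact abelian groups are mixing of all orders [Rok49]. ∎

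The next two lemmas identify $h$ as an isoperimetric constant.

**Lemma 2.2.** *Let $F\subset N$ be finite and $\varepsilon>0$. For all large $L$ there is a finite, non-empty $P\subset N$ with $\log|P|\leq(h+\varepsilon)L$ such that at least $(1-\varepsilon)|P|$ points $p\in P$ satisfy $p+M^jF\subset P$ for all $0\leq j<L$.*

*Proof.* Applying a power of $M$, we may assume $F\subset\mathbb Z^d$. Put $D:=R(M^LB^++L^dB^-)$ and $P:=\mathbb Z^d\cap D$. Given $\delta>0$, we can choose $R$ independently of $L$ so that $\delta D$ contains $[-1,1]^d$ and all $M^jF$ with $0\leq j<L$. The points of $P\cap(1-\delta)D$ have the required property. For small $\delta$ both assertions now follow from (2.2), since $\log\operatorname{vol}D=hL+O(\log L)$. ∎

**Lemma 2.3.** *For $0<\varepsilon<h$ there is a finite $F\subset N$ such that every finite, non-empty $P\subset N$ satisfies*
$$\big|\{(p,y)\in P\times\mathbb Z\mid p+M^yF\subset P\}\big|\leq\frac{|P|\log|P|}{h-\varepsilon}.$$

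*Proof.* Let $K\subset E^+$ be the ball of radius $1/8$, and let $\ell$ be so large that $\|M^{-\ell}|_{E^+}\|\leq1/2$. Choose a maximal symmetric set $F\subset\mathbb Z^d$ containing $0$ whose points have projections in $M^\ell K$ at mutual distances at least $1$. Since $\pi(\mathbb Z^d)$ is relatively dense in $E^+$, a volume comparison gives $|F|\geq ce^{h\ell}$ for large $\ell$, with $c>0$ independent of $\ell$. Fix $\ell$ with $\log|F|\geq(h-\varepsilon)\ell$.

A finite sum $\sum_iM^{i\ell}f_i$ with $f_i\in F$ determines its terms. Indeed, a relation $\sum_{i\leq0}M^{i\ell}(f_i-f_i')=0$ with $f_0\neq f_0'$ would give
$$1\leq\|\pi(f_0-f_0')\|\leq\tfrac14\left(1+\tfrac12+\tfrac14+\cdots\right).$$

Let $y_1,\dots,y_q$ be distinct integers which are congruent modulo $\ell$. Take independent random variables $X_0,U_1,\dots,U_q$, with $X_0$ uniform on $P$ and $U_i$ uniform on $M^{y_i}F$. Put $X_i:=X_{i-1}+U_i$ if this point lies in $P$, and $X_i:=X_{i-1}$ otherwise. The transition probabilities are symmetric, so every $X_i$ is uniform on $P$. By the previous paragraph, $X_0$ and $X_q$ determine all the $X_i$. The chain rule for Shannon entropy therefore gives
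$$\log|P|\geq H(X_q\mid X_0)=\sum_{i=1}^qH(X_i\mid X_{i-1})\geq\sum_{i=1}^q\frac{|\{p\in P\mid p+M^{y_i}F\subset P\}|}{|P|}\log|F|.$$
Summing over the $\ell$ residue classes completes the proof. ∎

### 2.3. Mapping tori and their trees

Let $k\geq2$, and write $A_i:=A_{M_i}=N_i\rtimes C$ with $C:=\langle t\rangle$. Then
$$G:=G(M_1,\dots,M_k)=A_1*_C\dots*_CA_k=(N_1*\dots*N_k)\rtimes C.$$
We call $G$ *admissible* if all $M_i$ are ergodic, except that $M_1$ is allowed to be the $1\times1$ matrix $(1)$.

The Bass–Serre tree $T$ has *large* vertices $gA_i$ and *small* vertices $gC$, the neighbours of $gC$ being $gA_1,\dots,gA_k$. The group $N_i$ acts simply transitively on the neighbours of $A_i$, so $\{A_i\}$ is the only finite $A_i$-orbit of vertices.

If $M_i$ is ergodic, then $C\cap uCu^{-1}=\{e\}$ for all non-zero $u\in N_i$. A segment of length $5$ has two interior large vertices of different types. Hence an admissible group acts freely on the set of oriented segments of length $5$.

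Finally, $G$ contains hyperbolic elements with disjoint pairs of fixed ends. It therefore preserves no probability measure on the set $\overline T$ of vertices and ends. We give $\overline T$ the compact metrizable topology generated by the half-trees.

## 3. Measure equivalence of pairs

Let $\alpha$ and $\alpha'$ be automorphisms of groups $N$ and $N'$, not necessarily abelian, and put $A:=N\rtimes_\alpha\langle t\rangle$ and $A':=N'\rtimes_{\alpha'}\langle t'\rangle$.

**Definition 3.1.** A *pair coupling* is a coupling $(\Omega,\eta)$ of $A$ and $A'$ together with a subset $\Sigma\subset\Omega$ which is invariant under $t$ and $t'$ and is a fundamental domain for both $N$ and $N'$.

For $u\in N$ and $\omega\in\Sigma$ there is a unique $c(u,\omega)\in N'$ such that $u*\omega:=c(u,\omega)u\omega$ lies in $\Sigma$. This defines a measure preserving action $*$ of $N$ on $\Sigma$ and a cocycle $c$, such that each $c(\cdot,\omega)\colon N\to N'$ is bijective and
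$$\begin{aligned}t(u*\omega)&=\alpha(u)*t\omega,& c(\alpha(u),t\omega)&=c(u,\omega),\\ t'(u*\omega)&=u*t'\omega,& c(u,t'\omega)&=\alpha'(c(u,\omega)).\end{aligned}\tag{3.1}$$

Conversely, suppose that such $*$ and $c$ are given on a coupling $\Sigma$ of $\langle t\rangle$ and $\langle t'\rangle$. Then $N'\times\Sigma$ is a pair coupling, with $N'$ acting by left translation and
$$u(u',\omega):=(u'c(u,\omega)^{-1},u*\omega),\quad t(u',\omega):=(u',t\omega),\quad t'(u',\omega):=(\alpha'(u'),t'\omega).$$

Let $X,Y\subset\Sigma$ be fundamental domains for $t'$ and $t$, respectively, so that the index is $\eta(Y)/\eta(X)$. The *local index* is the $\langle t,t'\rangle$-invariant function $\kappa$ on $\Sigma$ determined by
$$\eta(B\cap Y)=\int_{B\cap X}\kappa\,d\eta\quad\text{for all }\langle t,t'\rangle\text{-invariant }B\subset\Sigma.$$

For the rest of this section, $A=A_M$ and $A'=A_{M'}$ for ergodic matrices with entropies $h$ and $h'$.

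### 3.1. The index of a pair coupling

**Lemma 3.2.** *The local index of a pair coupling is invariant under the action $*$.*

*Proof.* Normalize $\eta(X)=1$ and fix $u\in N\setminus\{0\}$. We first prove the following claim.

> For every $B\subset\Sigma$ of finite measure and every $\varepsilon>0$, there is a set $B'$ of finite measure with $\eta(((M^ju)*B)\setminus B')<\varepsilon$ for all $j\in\mathbb Z$.

As $*$ commutes with $t'$, it suffices to treat $B=X$, and we may disregard finitely many $j$. Define $r(\omega)\in\mathbb Z$ by $\omega\in t'^{\,r(\omega)}X$. By (3.1) we have $c(u,\omega)=M'^{\,r(\omega)}b(\omega)$ for a $t'$-invariant function $b\colon\Sigma\to N'\setminus\{0\}$. Expanding $c(u+M^ju,x)$ in two ways gives, for $x\in X$,
$$c(u,x)+c(u,t^{-j}(u*x))=c(u,t^{-j}x)+c(u,(M^ju)*x).\tag{3.2}$$

The four points in (3.2) are images of $x$ under measure preserving transformations commuting with $t'$, so $b$ has the same distribution at each of them. Thus, outside a set of small measure, the four values of $b$ lie in a finite symmetric set $S$ independent of $j$. Let $R$ be given by Lemma 2.1 for $M'$ and $S$.

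We have $r(x)=0$. Since $t$ has a fundamental domain, $\eta(t^{-j}B_1\cap B_2)\to0$ as $|j|\to\infty$ whenever $B_1,B_2$ have finite measure. Hence $|r(t^{-j}x)|$ and $|r(t^{-j}(u*x))|$ tend to infinity in measure. For large $|j|$, equation (3.2) therefore forces $|r((M^ju)*x)|<R$ outside a set of small measure. This proves the claim.

Now put
$$J_L(\omega):=\{y\in\mathbb Z\mid t^jt'^y\omega\in Y\text{ for some }0\leq j<L\}.$$
Then $|J_L|$ is the $L$-th ergodic sum, for $t$ acting on $\Sigma/\langle t'\rangle$, of the integrable function $\omega\mapsto|\{y\mid t'^y\omega\in Y\}|$. The conditional expectation of this function on the invariant sets is $\kappa$, so $|J_L|/L\to\kappa$ in $L^1(X)$.

Given $\varepsilon>0$, the claim provides an $R$ such that, for every $j$, we have $(M^ju)*\omega\in\bigcup_{|i|\leq R}t^iY$ for all $\omega\in Y$ outside a set of measure $\varepsilon$. Suppose $R\leq j<L-R$, and that $\omega=t^jt'^yx$ is such a point of $Y$. Since $(M^ju)*\omega=t^jt'^y(u*x)$, we get $y\in J_L(u*x)$. Consequently
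$$\int_X|J_L(x)\setminus J_L(u*x)|\,d\eta(x)\leq\varepsilon L+2R\eta(Y).$$
Thus $\kappa(x)\leq\kappa(u*x)$ almost everywhere, and replacing $u$ by $-u$ gives equality. ∎

**Proposition 3.3.** *The local index of every pair coupling of $A_M$ and $A_{M'}$ equals $h/h'$ almost everywhere.*

*Proof.* By Lemma 3.2, the sets $\{\kappa>h/h'\}$ and $\{\kappa<h/h'\}$ define pair couplings unless they are null. It therefore suffices to show that every pair coupling has index $h/h'$. Normalize $\eta(X)=1$. By symmetry, we only need to prove $\eta(Y)\leq h/h'$.

Fix a small $\varepsilon>0$ and let $F'\subset N'$ be given by Lemma 2.3. Choose a finite $F\subset N$ such that
$$Y_0:=\{\omega\in Y\mid F'\subset c(F,\omega)\}$$
has measure at least $\eta(Y)-\varepsilon$. Take $L$ and $P$ as in Lemma 2.2, and let $P_0$ be the set of $p\in P$ with $p+M^jF\subset P$ for all $0\leq j<L$. For $x\in X$, the set $P_x:=c(P,x)\subset N'$ has cardinality $|P|$.

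Consider the triples $(p,j,y)$ with $p\in P_0$, $0\leq j<L$ and $\omega:=t^{-j}t'^{-y}(p*x)\in Y_0$. For such a triple and $f\in F$, (3.1) gives
$$c(p+M^jf,x)=c(p,x)+M'^yc(f,\omega),$$
and so $c(p,x)+M'^yF'\subset P_x$. Moreover, $p$ and $y$ determine $j$, because $Y$ is a fundamental domain for $t$. By Lemma 2.3 there are thus at most $|P|\log|P|/(h'-\varepsilon)$ triples.

On the other hand, $t^{-j}(p*X)$ is a fundamental domain for $t'$. For fixed $p$ and $j$, the number of possible $y$ therefore has integral $\eta(Y_0)$ over $X$. Altogether,
$$(1-\varepsilon)|P|L(\eta(Y)-\varepsilon)\leq\frac{|P|(h+\varepsilon)L}{h'-\varepsilon},$$
and we let $\varepsilon\to0$. ∎

### 3.2. Existence of pair couplings

We shall construct random bijections from an auxiliary group onto $N$ and onto $N'$. The auxiliary group is attached to a random hierarchy of intervals in $\mathbb R$ and does not depend on the matrices.

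Put $\ell_0:=1$ and $\ell_n:=2\ell_{n-1}+2n^4$. An *$n$-block* is a half-open interval $I$ of length $\ell_n$. For $n\geq1$ we divide it, from left to right, into an $(n-1)$-block $I_1$, a spacer of length $n^4$, an $(n-1)$-block $I_2$ and a second spacer of length $n^4$. We call $I_1$ and $I_2$ the *halves* of $I$.

A *tower* $\tau$ is a sequence of $n$-blocks $I^{(n)}$, defined for large $n$, whose union is $\mathbb R$ and in which each block is a half of the next. Sequences which agree eventually are identified. Since $\ell_n/2^n$ is bounded, cutting and stacking with these spacers gives a flow on a finite measure space, and thereby a translation invariant probability measure on the space of towers.

Let $V_n:=(\mathbb Z/2)^{\lfloor\ell_n/\log2\rfloor}$ and fix embeddings $V_{n-1}\oplus V_{n-1}\subset V_n$. Attach a copy $V_I$ of $V_n$ to every $n$-block, so that $V_{I_1}\oplus V_{I_2}\subset V_I$. Put $V(\tau):=\bigcup_nV_{I^{(n)}}$. The groups attached to a tower and to its translates are canonically identified.

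Now fix a phase $\theta\in\mathbb R$, and call $j\in\mathbb Z$ a *site* of $I$ if $\theta+jh\in I$. For large $n$ and an $n$-block $I$ with sites $a,\dots,a+L-1$, define
$$\Lambda_I:=M^a\mathbb Z^d,\qquad B_I:=M^a\big(\lambda_IM^LB^++e^{n^3}B^-\big),$$
where $\lambda_I>0$ is chosen so that $\operatorname{vol}(M^{-a}B_I)=(1+e^{-n})|V_I|$. Note that $\Lambda_{I_2}\subset\Lambda_{I_1}=\Lambda_I\subset N$. All implied constants below depend only on $M$ and the choice of $B^\pm$.

**Lemma 3.4.** *There is an $n_0$ such that the following hold for all $n$-blocks $I$ with $n\geq n_0$.*

1. *$B_{I_1}+B_{I_2}\subset e^{-n}B_I$.*
2. *$M^j[-1,1]^d\subset e^{-2n}B_I$ for every site $j$ of $I_1$ or $I_2$.*
3. *$\Lambda_{I_2}\cap e^nB_{I_1}\cap e^nB_{I_2}=\{0\}$.*

*Proof.* We may assume $a=0$. Since $hL=\ell_n+O(1)=\log|V_I|+O(1)$, we have $L=O(2^n)$ and $e^{-O(n^3)}\leq\lambda_I\leq O(1)$.

The sets on the left in (1) and (2) have $E^-$-components of size at most $e^{(n-1)^3+O(n)}$. Because of the last spacer, their $E^+$-components have size $O(e^{-cn^4})$ after applying $M^{-L}$, for some $c>0$. This proves (1) and (2).

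For (3), let $a_2$ be the first site of $I_2$, and apply $M^{-a_2}$ to a vector in the intersection. The result lies in $\mathbb Z^d$. Its $E^-$-component is $O(e^{n+n^3})$, as the original vector lies in $e^nB_{I_2}$. Its $E^+$-component is $O(e^{n-cn^4})$, as the original vector lies in $e^nB_{I_1}$ and the halves are separated by a spacer. By (2.1), it is zero. ∎

For a map $\varphi$ between abelian groups with $\varphi(0)=0$, we call $\varphi(v+\cdot)-\varphi(v)$ the *rerooting* of $\varphi$ at $v$.

**Lemma 3.5.** *There is a measurable family of probability measures $\nu_{\tau,\theta}$ on the bijections $\varphi\colon V(\tau)\to N$ with $\varphi(0)=0$, invariant under all rerootings, such that*
$$\nu_{\tau+x,\theta+x}=\nu_{\tau,\theta}\quad(x\in\mathbb R)\qquad\text{and}\qquad\nu_{\tau,\theta-h}=M_*\nu_{\tau,\theta}.\tag{3.3}$$

*Proof.* An *$I$-cube* is a subset of $\Lambda_I$, contained in a translate of $B_I$, together with a simply transitive action of $V_I$ on it. For every $n$-block with $n\geq n_0$ we construct a random family $\mathcal C_I$ of disjoint $I$-cubes whose law is $\Lambda_I$-invariant. On the event that $0$ is covered, $v\mapsto v\cdot0$ is an injection $V_I\to N$. Let $\nu_I$ be its law, which has total mass at most one. We shall arrange that
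$$\|\nu_I\|=1-O(e^{-n})\quad\text{and, for }n>n_0,\quad\big\|\nu_I|_{V_{I_i}}-\nu_{I_i}\big\|=O(e^{-n})\quad(i=1,2),\tag{3.4}$$
where $\nu_I|_{V_{I_i}}$ denotes the law of the restricted injection and the norm is total variation. We enlarge $n_0$ when necessary.

*Step 1: packing $\Lambda_I$ with products of cubes.* Suppose $n>n_0$. Independent copies of $\mathcal C_{I_1}$ and $\mathcal C_{I_2}$ give an invariant random family $\mathcal P$ of disjoint product sets in $\widetilde\Lambda:=\Lambda_{I_1}\times\Lambda_{I_2}$, each with a simply transitive action of $V_{I_1}\oplus V_{I_2}$. Use the norm with unit ball $B_{I_1}\times B_{I_2}$, and let $D_r\subset\widetilde\Lambda$ be the ball of radius $r$. The members of $\mathcal P$ have diameter at most $2$.

Put $\rho:=e^n/3$. By Lemma 3.4(3), the addition map $\sigma\colon\widetilde\Lambda\to\Lambda_I$ is injective on $D_{\rho+2}$. By Lemma 3.4(2) for the two halves and (2.2),
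$$|D_{\rho-2}|/|D_{\rho+2}|=1-O(e^{-n}).$$

Give every $x\in\Lambda_I$ a uniform label in $[0,1]$ and a copy $\mathcal P_x$ of $\mathcal P$, all independent. Assign each $y\in\Lambda_I$ to the point with least label in $y+\sigma(D_\rho)$. For $Q\in\mathcal P_x$, keep the set $x+\sigma(Q)$, with its transported action, provided that $Q\subset D_\rho$ and all points of $x+\sigma(Q)$ are assigned to $x$. We call the sets which are kept *products*. They are disjoint, and their joint law is $\Lambda_I$-invariant.

With probability $1-O(e^{-n})$, the least label in $\sigma(D_{\rho+2})$ occurs at a point $x=-\sigma(w)$ with $w\in D_{\rho-2}$. In that case all of $\sigma(D_2)$ is assigned to $x$, so the member of $\mathcal P_x$ containing $w$, if there is one, is kept. Since $\mathcal P_x$ is invariant and independent of the labels, we conclude the following, up to an error $O(e^{-n})$ in total variation: $0$ lies in a product, parametrized by
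$$(v_1,v_2)\mapsto\varphi_1(v_1)+\varphi_2(v_2),$$
where $(\varphi_1,\varphi_2)$ has law $\nu_{I_1}\otimes\nu_{I_2}$.

*Step 2: assembling the products.* Tile $\mathbb R^d$ periodically by half-open translates of the parallelepiped $B_I$, with an independent uniform offset. By Lemma 3.4(2), (2.2) and the choice of $\lambda_I$, each tile contains between $|V_I|$ and $(1+O(e^{-n}))|V_I|$ points of $\Lambda_I$.

In each tile choose one $I$-cube in which as many products as possible occur, with their given actions, as orbits of $V_{I_1}\oplus V_{I_2}$. Make these choices uniformly and independently. This defines $\mathcal C_I$. For $n=n_0$ we do the same without any products.

The cube covers all but a proportion $O(e^{-n})$ of the lattice points in its tile. By invariance this gives the first estimate in (3.4), with a constant that does not depend on the previous levels.

By Lemma 3.4(1), the product containing $0$ is cut by the tiling with probability $O(e^{-n})$. In a given tile, either all the products contained in it are used, or the cube consists entirely of products. Hence the unused products inside a tile cover a proportion $O(e^{-n})$ of its lattice points. So $0$ lies in a used product with probability $1-O(e^{-n})$, and Step 1 gives the second estimate in (3.4).

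*Step 3: the limit.* Since $\mathcal C_I$ is invariant under translations, $\nu_I$ is invariant under rerooting. By (3.4), for fixed $k$ the measures $\nu_{I^{(n)}}|_{V_{I^{(k)}}}$ converge in total variation as $n\to\infty$. Their limit is a probability measure within $O(e^{-k})$ of $\nu_{I^{(k)}}$. These limits are consistent, and so define a probability measure $\nu_{\tau,\theta}$ on the injections $V(\tau)\to N$, invariant under rerooting.

To prove surjectivity, let $u=M^jw$ with $w\in\mathbb Z^d$, and put $I=I^{(n)}$. For large $n$, the integer $j$ is a site of a half of $I$, so that $u\in\Lambda_I\cap\|w\|_\infty e^{-2n}B_I$. With probability tending to one, $0$ and $u$ then lie in the same tile and are both covered, and hence lie in the same cube. Thus $u$ belongs to the image of $\nu_{\tau,\theta}$-almost every $\varphi$.

Finally, $\nu_I$ depends only on the sets of sites of $I$ and its iterated halves, and adding $1$ to all sites multiplies the whole construction by $M$. This gives measurability and (3.3). ∎

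We call a pair coupling *linear of index $\kappa$* if $\Sigma=\mathbb R\times Z$ with measure $\int\delta_s\otimes\mu_s\,ds$ for probability measures $\mu_s$, the action $*$ preserves $s$, and $t$ and $t'$ translate $s$ by $1$ and $-1/\kappa$, respectively.

**Proposition 3.6.** *The groups $A_M$ and $A_{M'}$ have a linear pair coupling of index $h/h'$.*

*Proof.* Let $Z$ be the space of bijections $\psi\colon N\to N'$ with $\psi(0)=0$. Let $u*\psi$ be the rerooting of $\psi$ at $u$, and put $c(u,\psi):=\psi(u)$.

Choose a random tower $\tau$. Given $\tau$, choose $\varphi$ and $\varphi'$ independently with the laws $\nu_{\tau,0}$ and $\nu'_{\tau,hs}$ provided by Lemma 3.5 for $M$ and $M'$. Let $\mu_s$ be the law of $\varphi'\circ\varphi^{-1}$.

Rerooting $\varphi'\circ\varphi^{-1}$ at $u$ amounts to rerooting both $\varphi$ and $\varphi'$ at $\varphi^{-1}(u)$. This is a bijection of the space of pairs which is piecewise given by the measure preserving diagonal action of $V(\tau)$. Hence $\mu_s$ is $*$-invariant.

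By (3.3) and the translation invariance of the law of $\tau$, the commuting transformations
$$t(s,\psi):=(s+1,\psi\circ M^{-1}),\qquad t'(s,\psi):=(s-h'/h,M'\circ\psi)$$
preserve $\int\delta_s\otimes\mu_s\,ds$. The identities (3.1) are immediate. ∎

**Theorem 3.7.** *For ergodic matrices $M$ and $M'$ the following are equivalent.*

1. *$h(M)=h(M')$.*
2. *$A_M$ and $A_{M'}$ have free, ergodic pmp actions on one space such that the groups have the same orbits, and $t$ and $t'$ have the same orbits.*

*Proof.* Given (2), the orbit relation of the groups is a pair coupling of index one, with $\Sigma$ the orbit relation of $t$. So (1) follows from Proposition 3.3.

Given (1), take the product of the coupling in Proposition 3.6 with a free pmp action of $A_M\times A_{M'}$. The set $\{0\leq s<1\}\subset\Sigma$ is a fundamental domain for both $t$ and $t'$ on $\Sigma$, and for both groups on $\Omega$. The two induced actions on this set are free and have the required orbits, and we pass to an ergodic component. ∎

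## 4. Measure equivalence of mapping tori

Let $\Omega$ be a coupling of a group $\Gamma$ with an admissible group $G'$, whose tree is $T'$. For $S\leq\Gamma$, an *$S$-invariant map* will mean a measurable, $S$-invariant and $G'$-equivariant map from a non-null $S\times G'$-invariant subset of $\Omega$ to a $G'$-space. We speak accordingly of invariant vertices and invariant sets of ends.

There is no $\Gamma$-invariant non-empty finite subset of $\overline{T'}$, since it would push the finite measure on $\Omega/\Gamma$ forward to a $G'$-invariant measure on $\overline{T'}$. The following lemma is essentially the argument of [Ada94].

**Lemma 4.1.** *Let $S\leq\Gamma$ be infinite.*

1. *There is no $S$-invariant map into a countable $G'$-set with finite stabilizers. In particular, no non-null set carries both an $S$-invariant vertex and an $S$-invariant non-empty finite set of ends.*
2. *Suppose $S$ is amenable, and let $H_S$ be the complement of the largest set carrying an $S$-invariant vertex. On $H_S$ there is a largest $S$-invariant finite set of ends $\partial_S$, and it has one or two elements.*

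*Proof.* A non-null fibre of a map as in (1) would be an $S$-invariant set of finite measure. This is impossible, as $S$ is infinite and has a fundamental domain. A vertex and a non-empty finite set of ends determine a non-empty finite set of segments of length $5$, and such a set has finite stabilizer. This proves (1).

For (2), amenability gives an $S$-invariant map $\Omega\to\operatorname{Prob}(\overline{T'})$. A measure which charges the vertices determines a vertex equivariantly: take the centre of its set of heaviest vertices and, if this is an edge, its large endpoint. A measure on the ends which is not supported on two points also determines a vertex, by first taking medians of distinct triples. On $H_S$, all invariant measures are therefore supported on at most two ends. For the same reason, the union of two invariant finite sets of ends has at most two elements, so there is a largest one. ∎

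From now on $\Gamma=G$ is also admissible. The proof of the next lemma is a version of the uniqueness of maximal hyperfinite subrelations in hyperbolic settings; cf. [Bow18].

**Lemma 4.2.** *Each $A_i$ has an invariant vertex defined on all of $\Omega$.*

*Proof.* Clearly $H_C\subset H_{A_i}$. On $H_{A_i}$ the set $\partial_{A_i}$ is $C$-invariant, so Lemma 4.1(1) gives $H_C=H_{A_i}$. This set is therefore $G$-invariant, and on it $\partial_{A_i}\subset\partial_C$. It suffices to prove equality for all $i$, since $\partial_C$ is then $G$-invariant and $H_C$ must be null.

Put $A:=A_i$, and suppose that $\partial_A=\{\xi\}$ and $\partial_C=\{\xi,\zeta\}$, with $\xi\neq\zeta$, on a non-null $C\times G'$-invariant set $\Omega_0$. Then $\xi$ is an $A$-invariant end on $A\Omega_0$. Let $\mathcal S$ be the set of oriented segments of length $5$ in $T'$. Since $G'$ acts freely on $\mathcal S$, the group $A$ acts freely and with a fundamental domain on
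$$(\Omega\times\mathcal S)/G'\cong\Omega\times(\mathcal S/G').$$

Let $D$ consist of the classes $[\omega,\gamma]$ with $\omega\in\Omega_0$ and $\gamma$ a segment of the oriented line from $\zeta(\omega)$ to $\xi(\omega)$. Define $p\colon AD\to AD$ by sliding $\gamma$ one step towards $\xi(\omega)$. This map commutes with $A$. It is *locally measure preserving*, in the sense that its domain is a countable union of sets on which it is injective and measure preserving.

On $D$ the map $p$ is invertible, and its orbits are the fibres of $D\to\Omega_0/G'$. A wandering set for $p$ on $D/C$ would thus give a wandering set for $C$ on the finite measure space $\Omega_0/G'$. Hence $p$ is conservative on $D/C$.

Let $B\subset AD/A$ have finite measure. Applying forward and backward recurrence to the preimage of $B$ in $D/C$, we see that the first return map $p_B\colon B\to B$ is defined almost everywhere and is essentially onto. It is locally measure preserving, so the number of preimages under $p_B$ has average one over $B$. Therefore $p_B$ is essentially injective. Exhausting $AD/A$ by such sets shows that $p$ is essentially injective on $AD/A$, and hence on $AD$, since $A$ acts freely.

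Now fix $\omega\in A\Omega_0$ and consider the lines from $\zeta(a\omega)$ to $\xi(\omega)$, for $a\in A$ with $a\omega\in\Omega_0$. Any two of them share a ray, so by injectivity of $p$ they coincide. Their common initial end is $A$-invariant and different from $\xi$, contradicting the maximality of $\partial_A$. ∎

Call two distinct large vertices *linked* if their stabilizers have infinite intersection.

**Proposition 4.3.** *Let $\Omega$ be a coupling of admissible groups $G$ and $G'$. There is a measurable family of bijections $f_\omega$ from the large vertices of $T$ to those of $T'$, preserving the linking relation in both directions, such that $f_{gg'\omega}(gv)=g'f_\omega(v)$.*

*Proof.* Choose $A_i$-invariant vertices $v_i(\omega)$ by Lemma 4.2. We may take them to be large, replacing a small vertex by its neighbour of the first type. Put $f_\omega(gA_i):=v_i(g^{-1}\omega)$, and define $f'_\omega$ in the opposite direction in the same way.

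The map $\omega\mapsto f'_\omega f_\omega(A_i)$ is $G'$-invariant and $A_i$-equivariant. Its distribution over $\Omega/G'$ is an $A_i$-invariant finite measure on the vertices of $T$, and is therefore concentrated at $A_i$. By equivariance $f'_\omega f_\omega=\mathrm{id}$, and by symmetry $f_\omega f'_\omega=\mathrm{id}$.

If $v$ and $w$ are fixed by an infinite subgroup $S$, then $\omega\mapsto(f_\omega(v),f_\omega(w))$ is $S$-invariant. By Lemma 4.1(1), this pair is linked almost everywhere. The same applies to $f'_\omega$. ∎

**Theorem 4.4.** *Let $G=G(M_1,\dots,M_k)$ and $G'=G(M_1',\dots,M_l')$, where all matrices are ergodic and $k,l\geq2$. Then $G$ and $G'$ are ME if and only if $k=l$ and, after reordering, $h(M_i)=\kappa h(M_i')$ for some $\kappa>0$ and all $i$. In this case every coupling has index $\kappa$.*

*Proof.* Let $\Omega$ be a coupling. As all matrices are ergodic, two large vertices are linked exactly when they are at distance $2$. The maximal sets of pairwise linked vertices are thus the sets of neighbours of the small vertices. Hence $k=l$, and the maps $f_\omega$ of Proposition 4.3 extend equivariantly to isomorphisms $T\to T'$.

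The set $\Sigma:=\{\omega\mid f_\omega(C)=C'\}$ is invariant under $t$ and $t'$. It is a fundamental domain for $N_1*\dots*N_k$ and for $N'_1*\dots*N'_k$, because these groups act simply transitively on the small vertices. So $(\Omega,\Sigma)$ is a pair coupling. Denote its local index by $\kappa$.

In the same way, whenever $\Omega_{ij}:=\{\omega\mid f_\omega(A_i)=A'_j\}$ is non-null, it is a pair coupling of $A_i$ and $A_j'$ with distinguished subset $\Sigma\cap\Omega_{ij}$. The local index depends only on the actions of $t$ and $t'$, so Proposition 3.3 gives
$$\kappa=h(M_i)/h(M_j')\quad\text{on }\Sigma\cap\Omega_{ij}.$$
For $\omega\in\Sigma$, the map $f_\omega$ sends the neighbours of $C$ bijectively to those of $C'$. Thus, for almost every $\omega\in\Sigma$, the two lists of entropies are proportional after reordering, with factor $\kappa(\omega)$. In particular $\kappa$ is the constant $\sum_ih(M_i)/\sum_ih(M_i')$, which is then the index of $\Omega$.

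Conversely, suppose that $h(M_i)=\kappa h(M_i')$ for all $i$. Proposition 3.6 gives linear pair couplings $\mathbb R\times Z_i$ of $A_i$ and $A_i'$, all of index $\kappa$, with fibre measures $\mu^i_s$ and cocycles $c_i$. Put
$$\Sigma:=\mathbb R\times Z_1\times\dots\times Z_k,\qquad\eta:=\int\delta_s\otimes\mu_s^1\otimes\dots\otimes\mu_s^k\,ds.$$
Let $t$ and $t'$ act diagonally, and let $N_i$ act on the coordinates $(s,z_i)$.

The actions and cocycles extend to an action of $N_1*\dots*N_k$ and a cocycle $c$ with values in $N_1'*\dots*N_k'$. The identities (3.1) hold because they hold on each free factor. Each $c_i(\cdot,\omega)$ is a bijection preserving the identity, so $c(\cdot,\omega)$ maps reduced words bijectively to reduced words, one letter at a time. We have thus obtained a pair coupling of $G$ and $G'$. ∎

**Theorem 4.5.** *For non-zero integers $m,n,m',n'$, the groups $W(m,n)$ and $W(m',n')$ are ME if and only if $(\log|m|,\log|n|)$ and $(\log|m'|,\log|n'|)$ agree up to order and a positive factor.*

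*Proof.* We have $W(m,n)=G((m),(n))$, and this group contains $W(m^2,n^2)$ with index two. We may therefore assume $1\leq m\leq n$ and $1\leq m'\leq n'$. Theorem 4.4 covers the case $m,m'\geq2$.

The groups $W(1,n)$ with $n\geq2$ are pairwise ME. Indeed, $\mathbb Z\times\langle t\rangle$ has a linear pair coupling with itself of any index, given by $\Sigma=\mathbb R$, the trivial action $*$ and $c(u,s)=u$. The second half of the proof of Theorem 4.4 therefore applies.

In the tree of $W(1,n)$ the group $C$ fixes infinitely many large vertices, and these are pairwise linked. When $m'\geq2$, sets of pairwise linked vertices for $W(m',n')$ have at most two elements. By Proposition 4.3, $W(1,n)$ with $n\geq2$ is not ME to such a group.

It remains to exclude a coupling of $\Gamma:=W(1,1)=\mathbb F_2\times\mathbb Z$ with an admissible group. Let $S$ be the centre of $\Gamma$. By maximality, $H_S$ and $\partial_S$ are $\Gamma$-invariant, so $H_S$ is null. By Lemma 4.1(1), any two $S$-invariant vertices are at distance at most $4$. The essential union of all $S$-invariant vertices is therefore a bounded, non-empty, $\Gamma$-invariant set. Its centre yields a $\Gamma$-invariant vertex, which is impossible. ∎

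**Corollary 4.6.** *For $k,|m|\geq2$ put $D(k,m):=\langle a,t\mid t^kat^{-k}=a^m\rangle$. Two such groups $D(k,m)$ and $D(k',m')$ are ME if and only if $k=k'$, and they admit orbit equivalent free, ergodic pmp actions if and only if, in addition, $|m|=|m'|$. The groups $D(2,2)$ and $D(2,3)$ are ME, but no finite index subgroup of the first is orbit equivalent to a finite index subgroup of the second.*

*Proof.* The kernel of the $t$-exponent modulo $k$ is generated by $t^k$ and the elements $t^iat^{-i}$ with $0\leq i<k$. It is isomorphic to $G((m),\dots,(m))$ with $k$ entries. By Theorem 4.4, the two groups are ME exactly when $k=k'$, and every coupling then has index $\log|m|/\log|m'|$. Passing to finite index subgroups changes the possible indices by rational factors, and $\log2/\log3$ is irrational. ∎

**Corollary 4.7.** *Let $G$ and $G'$ be as in Theorem 4.4, with free, ergodic pmp actions on $X$ and $X'$. If $L^\infty(X)\rtimes G\cong L^\infty(X')\rtimes G'$, then the lists $(h(M_i))$ and $(h(M_i'))$ agree up to order. Moreover, $L^\infty(X)\rtimes G$ has trivial fundamental group.*

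*Proof.* By [Ioa15, Theorem 1.1], a free, ergodic pmp action of an amalgam $\Gamma_1*_\Lambda\Gamma_2$ has a crossed product with a unique Cartan subalgebra up to unitary conjugacy, provided that $[\Gamma_1:\Lambda]\geq2$, $[\Gamma_2:\Lambda]\geq3$ and finitely many conjugates of $\Lambda$ have finite intersection. By Section 2.3, this applies to $G$ and $G'$. Every isomorphism between amplifications of the crossed products therefore gives a stable orbit equivalence with the corresponding compression constant. Both assertions now follow from the index statement in Theorem 4.4. ∎

## References

[Ada94] S. Adams, *Indecomposability of equivalence relations generated by word hyperbolic groups*, Topology 33 (1994).

[Bow18] L. Bowen, *Equivalence relations that act on bundles of hyperbolic spaces*, Ergodic Theory Dynam. Systems 38 (2018).

[CM17] C. Cashen and A. Martin, *Quasi-isometries between groups with two-ended splittings*, Math. Proc. Cambridge Philos. Soc. 162 (2017).

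[DKLMT22] T. Delabie, J. Koivisto, F. Le Maître and R. Tessera, *Quantitative measure equivalence between amenable groups*, Ann. H. Lebesgue 5 (2022).

[DS05] C. Druţu and M. Sapir, *Non-linear residually finite groups*, J. Algebra 284 (2005).

[Dye59] H. A. Dye, *On groups of measure preserving transformations. I*, Amer. J. Math. 81 (1959).

[Fur99] A. Furman, *Gromov's measure equivalence and rigidity of higher rank lattices* and *Orbit equivalence rigidity*, Ann. of Math. 150 (1999), 1059–1081 and 1083–1108.

[Gab00] D. Gaboriau, *Coût des relations d'équivalence et des groupes*, Invent. Math. 139 (2000).

[Gab02] D. Gaboriau, *Invariants $\ell^2$ de relations d'équivalence et de groupes*, Publ. Math. IHÉS 95 (2002).

[GPTTW26] D. Gaboriau, A. Poulin, A. Tserunyan, R. Tucker-Drob and K. Wróbel, *The measure equivalence classification of Baumslag–Solitar groups*, arXiv:2610.34323.

[Gro93] M. Gromov, *Asymptotic invariants of infinite groups*, London Math. Soc. Lecture Note Ser. 182 (1993).

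[HH22] C. Horbez and J. Huang, *Measure equivalence rigidity among the Higman groups*, arXiv preprint (2022).

[Ioa15] A. Ioana, *Cartan subalgebras of amalgamated free product $\mathrm{II}_1$ factors*, Ann. Sci. Éc. Norm. Supér. 48 (2015).

[Kat71] Y. Katznelson, *Ergodic automorphisms of $T^n$ are Bernoulli shifts*, Israel J. Math. 10 (1971).

[Kid11] Y. Kida, *Rigidity of amalgamated free products in measure equivalence*, J. Topol. 4 (2011).

[Kid14] Y. Kida, *Invariants of orbit equivalence relations and Baumslag–Solitar groups*, Tohoku Math. J. 66 (2014).

[OW80] D. Ornstein and B. Weiss, *Ergodic theory of amenable group actions. I. The Rohlin lemma*, Bull. Amer. Math. Soc. 2 (1980).

[Rok49] V. A. Rokhlin, *On endomorphisms of compact commutative groups*, Izv. Akad. Nauk SSSR Ser. Mat. 13 (1949).

[Weh73] B. A. F. Wehrfritz, *Generalized free products of linear groups*, Proc. London Math. Soc. 27 (1973).
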